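\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\wid}{width}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\title{Tight bounds for translative coverings by planks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A \emph{plank} of width $\epsilon$ is the region enclosed by two parallel hyperplanes that are $\epsilon$ apart. How many such planks guarantee, whatever their directions, that suitable translates of them cover the unit ball in $\R^d$?

A covering is \emph{non-dissective} if its planks can be laid down successively without ever disconnecting the uncovered set. For such coverings in $\R^3$, Kupavskii and Pach placed the answer between $c/\epsilon^{4/3}$ and $C/\epsilon^{7/4}$. We prove that it is $\Theta(\epsilon^{-d/2})$ in every dimension $d\ge 2$. We also show that for unrestricted coverings the answer is $\Theta(\epsilon^{-1}\log(1/\epsilon))$ for every $d\ge 3$. This disproves a conjecture of Makai and Pach from 1983.
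\end{abstract}

\section{Introduction}

By a {\it plank} in $\R^d$ we mean the closed set of points lying between two parallel hyperplanes. Its {\it width} is the distance between them. We write $B^d$ for the ball of unit radius.

Answering a question of Tarski, Bang~\cite{Ban51} proved that planks covering a convex body have total width at least the minimal width of the body. Groemer~\cite{Gr81} and Makai and Pach~\cite{MaP83} asked for a converse. Say that a collection of planks permits a \emph{translative covering} of a set if its members can be translated, independently of each other, so as to cover the set. Does a large total width force a translative covering of $B^d$? For $d=2$ it does, as was shown in~\cite{MaP83} and by Erd\H os and Straus (see~\cite{Gr81}). In higher dimensions, the question has remained open even for planks of equal width; see \cite[Section 3.4]{BrMP05} and~\cite{KuP26}.

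\begin{conj}[Makai--Pach \cite{MaP83}]\label{conj1}
Let $d\ge 3$. If $C_d$ is large enough, then any $C_d/\epsilon$ planks of width $\epsilon$ permit a translative covering of $B^d$.
\end{conj}

Groemer~\cite{Gr81} proved that planks of widths $w_1,w_2,\ldots$ permit a translative covering of $B^d$ as soon as $\sum w_i^{(d+1)/2}$ is large enough. Kupavskii and Pach \cite[Theorem 2]{KuP17} showed that planks of widths $w_1\ge\dots\ge w_n$ with $\sum w_i\ge 3d\log(2/w_n)$ permit a translative covering of a ball of diameter $1-w_n/2$. In particular, Conjecture~\ref{conj1} holds up to a factor of $\log(1/\epsilon)$. Groemer's procedure needs more planks, but it never breaks the uncovered set into parts. This motivated the following notion.

\begin{defi}[\cite{KuP26}]
A translative covering of a convex body $K$ is {\it non-dissective} if the translated planks can be listed as $P'_1,\ldots,P'_k$ so that $K\setminus(P'_1\cup\dots\cup P'_j)$ is connected (or empty) for every $j$.
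\end{defi}

Let $f(d,\epsilon)$ be the least integer $k$ such that any $k$ planks of width $\epsilon$ permit a non-dissective translative covering of $B^d$. The main theorem of Kupavskii and Pach~\cite{KuP26} states that
$$c\epsilon^{-4/3}\le f(3,\epsilon)\le C\epsilon^{-7/4}.$$
For $d>3$, they indicate that their arguments lead to the exponents $\frac{2(d-1)}d$ and $\frac{d+1}2-\frac{d-1}{d^2-d+2}$. We determine the order of magnitude of $f(d,\epsilon)$ in all dimensions.

\begin{thm}\label{thm1}
For every $d\ge 2$, there are $c_d,C_d>0$ such that for all $0<\epsilon\le 1$,
$$c_d\epsilon^{-d/2}\le f(d,\epsilon)\le C_d\epsilon^{-d/2}.$$
\end{thm}

Thus, $f(3,\epsilon)=\Theta(\epsilon^{-3/2})$. The upper bound does not require the widths to be equal. We prove it in the following form, which strengthens Groemer's theorem.

\begin{thm}\label{thm2}
For every $d\ge 2$, there is $C_d$ such that any planks of widths $w_1,\ldots,w_k$ with $\sum w_i^{d/2}\ge C_d$ permit a non-dissective translative covering of $B^d$.
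\end{thm}

The lower bound in Theorem~\ref{thm1} comes from planks with random directions. Such planks also settle the unrestricted problem. Define $g(d,\epsilon)$ in the same way as $f(d,\epsilon)$, but allowing all translative coverings.

\begin{thm}\label{thm3}
There is $c>0$ such that for all $d\ge 3$ and $0<\epsilon\le 1/2$,
$$g(d,\epsilon)\ge c\,\epsilon^{-1}\log(1/\epsilon).$$
\end{thm}

Hence, Conjecture~\ref{conj1} is false for every $d\ge 3$. Together with the result of~\cite{KuP17} quoted above, Theorem~\ref{thm3} gives $g(d,\epsilon)=\Theta(\epsilon^{-1}\log(1/\epsilon))$.
\smallskip

Sections~\ref{sec2} and~\ref{sec3} contain the proofs of the two halves of Theorem~\ref{thm1}. Theorem~\ref{thm3} is proved in Section~\ref{sec4}, which can be read on its own. Section~\ref{sec5} includes a consequence for coverings of the whole space. Throughout, implied constants depend only on $d$, and the unit sphere carries its uniform probability measure.

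\section{Proof of Theorem~\ref{thm1} -- Lower bound}\label{sec2}

Put $\kappa=\Vol B^d$, and let $\wid_u A$ denote the width of a set $A$ in the direction of a unit vector $u$. Given closed half-spaces $H_1,\ldots,H_n$, set
$$K_0=B^d,\qquad K_i=K_{i-1}\setminus H_i,\qquad A_i=K_{i-1}\cap H_i.$$
If $K_n=\emptyset$, we call the sequence a \emph{peeling}. The convex sets $A_i$, which then partition $B^d$, are its \emph{pieces}.

Every non-dissective covering yields a peeling. Indeed, the set left uncovered after step $i$ is connected, so it lies on one side of $P'_i$. Let $H_i$ be the union of $P_i'$ and the other side. Then $A_i$ is the part of the ball that is first covered by $P_i'$.

Our key lemma says that the directions of planks with large pieces are largely confined to one of a few small sets.

\begin{lem}\label{lem1}
There is $a=a(d)\ge 1$ with the following property. For every $\epsilon>0$, $\rho\ge 2$ and positive integer $m$, there is a family of at most $\rho^{am}$ centrally symmetric subsets of $S^{d-1}$, called \emph{containers}, such that
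\begin{enumerate}
\item each container has measure at most $\rho^a m^2\epsilon^d$;
\item if, in a non-dissective covering of $B^d$ by planks of width $\epsilon$, some $m$ planks have pieces of volume at least $\kappa/(\rho m)$ each, then at least $m/2$ of them have their normal vectors in the same container.
\end{enumerate}
\end{lem}

Let us first deduce the lower bound. Take $k$ planks of width $\epsilon$ whose normal vectors are independent and uniformly distributed. Put $\gamma=1/(3a)$ and $\rho_m=\gamma^{-1}(k/m)^\gamma$ for $1\le m\le k$. Suppose that these planks permit a non-dissective covering, and let $v_1\ge\dots\ge v_k$ be the volumes of its pieces. As
$$\sum_{m=1}^k\frac{\kappa}{\rho_m m}=\kappa\gamma k^{-\gamma}\sum_{m=1}^k m^{\gamma-1}\le\kappa=\sum_{m=1}^k v_m,$$
we have $v_m\ge\kappa/(\rho_m m)$ for some $m$. Therefore, one of the containers for the parameters $\epsilon,\rho_m,m$ holds at least $h=\lceil m/2\rceil$ of our random vectors. For a given $m$, the probability of this event is at most
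$$\rho_m^{am}\binom kh\big(\rho_m^am^2\epsilon^d\big)^h\le\big(2e\rho_m^{3a}km\epsilon^d\big)^h=\big(2e(3a)^{3a}k^2\epsilon^d\big)^h.$$
If $k\le c_d\epsilon^{-d/2}$ with $c_d$ small enough, this does not exceed $4^{-h}$. The sum over all $m$ is then at most $2/3$. Thus, some collection of $k$ planks permits no non-dissective covering, as required.
\medskip

We construct the containers by a sequence of yes-or-no questions, in the spirit of Kleitman and Winston~\cite{KlW82}. This needs two propositions. The first goes back to Macbeath~\cite{Mac51}.

\begin{prop}\label{prop1}
Let $A\subset\R^d$ be a bounded convex set of positive volume, and let $u$ be a unit vector. Then $A$ lies in a parallelepiped of volume at most $d!\Vol A$ that has two facets on the supporting hyperplanes of $A$ orthogonal to $u$.
\end{prop}

\begin{proof}
We may assume that $A$ is closed. Take a segment in $A$ joining the two hyperplanes, and let $A'$ be the projection of $A$ to $u^\perp$ along this segment. The length of the chord of $A$ over a point of $A'$ is a concave function of that point, so $\Vol A\ge\frac1d\wid_uA\cdot\Vol_{d-1}A'$. Now enclose $A'$ in a parallelepiped, by induction on $d$.
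\end{proof}

Fix $m$ and $\rho$, and set
$$W=\kappa/m,\qquad v=W/\rho,\qquad V=v/26,\qquad \eta=2^{-d}V/W.$$
For an affine bijection $\phi=(\phi_1,\ldots,\phi_d)$ of $\R^d$, write
$$Q_t(\phi)=\{x:\|\phi(x)\|_\infty\le t\},\qquad H(\phi)=\{x:\phi_1(x)\ge-1-\eta\}.$$
Call $\phi$ a \emph{frame} if $\Vol Q_1(\phi)\le d!\,W$. Two frames $\phi,\psi$ are \emph{close} if $\|\phi(x)-\psi(x)\|_\infty\le\eta$ for all $x\in Q_3(\phi)\cup Q_3(\psi)$. Fix a maximal family $\mathcal N$ of frames, no two of which are close, and order it arbitrarily. Then every frame is close to a member of $\mathcal N$. Finally, we say that a frame $\phi$ \emph{fits} a convex set $L$ if
$$L\cap H(\phi)\subset Q_2(\phi)\qquad\text{and}\qquad\Vol(L\cap H(\phi))\ge V.$$

The next statement is a relative of the economic cap covering theorem of B\'ar\'any and Larman~\cite{BaL88}, for a shrinking convex set. Like that theorem, it is proved with the help of the Macbeath regions $L\cap(2z-L)$. Note that $\rho\ge2$, so $\rho^{O(1)}$ absorbs constant factors.

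\begin{prop}\label{prop2}
Let $B^d\supset L_0\supset L_1\supset\cdots$ be convex sets. Then at most $\rho^{O(1)}m$ members of $\mathcal N$ fit at least one of them.
\end{prop}

\begin{proof}
For each such frame $\phi$, choose an index $s=s(\phi)$ such that $\phi$ fits $L_s$, and put $D=L_s\cap H(\phi)$. Then $V\le\Vol D\le 2^dd!\,W$. The function $z\mapsto\Vol(D\cap(2z-D))$ vanishes outside $D$, is bounded by $\Vol D$, and has integral $2^{-d}(\Vol D)^2$. Hence, the set $Z_\phi\subset D$ on which it is at least $2^{-d-1}V$ has volume at least $2^{-d-1}V$. Since $\kappa/V=26\rho m$, it is enough to show that every point $z$ belongs to at most $\rho^{O(1)}$ of the sets $Z_\phi$.

Fix $z$, and consider only the frames with $z\in Z_\phi$. For such a frame and $s=s(\phi)$, the set $M_s=L_s\cap(2z-L_s)$ is symmetric about the point $z\in H(\phi)$. So at least half of it lies in $D$, and $\Vol M_s=O(W)$. Also, $M_s\cap Q_2(\phi)$ contains $D\cap(2z-D)$, and therefore has volume $\Omega(V)$. The sets $M_s$ are nested. Let $M$ be the one that belongs to the smallest of the indices $s(\phi)$. Then $\Vol M=O(W)$, and $\Vol(M\cap Q_2(\phi))=\Omega(V)$ for all frames under consideration.

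Enclose $M$ in a parallelepiped as in Proposition~\ref{prop1}, and pass to affine coordinates in which this parallelepiped is $[-1,1]^d$. In these coordinates, each of our frames satisfies
$$\Vol\big([-1,1]^d\cap Q_2(\phi)\big)=\Omega(1/\rho),\qquad\Vol Q_1(\phi)=O(\rho).$$
By the first relation, each plank $\{|\phi_j|\le2\}$ meets the cube and has width $\Omega(1/\rho)$. Thus, all $d(d+1)$ coefficients of $\phi$ are $O(\rho)$. By the second, the determinant of the linear part of $\phi$ has absolute value $\Omega(1/\rho)$. By Cramer's rule, $Q_3(\phi)$ lies within distance $\rho^{O(1)}$ of the origin. As $\eta=\Omega(1/\rho)$, two such frames are close whenever their coefficients differ by at most $\rho^{-C}$, for a suitable $C=C(d)$. By the pigeonhole principle, at most $\rho^{O(1)}$ of them belong to $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem1}]
Consider a covering and $m$ of its planks as in part 2 of the lemma.
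\smallskip

\textbf{Step 1: Shortening the peeling.} Keep only the half-spaces that belong to these $m$ planks, in their original order, and append a half-space containing $B^d$. This is again a peeling, and the $m$ pieces in question can only have grown.

Inserting a translate $H'\subset H$ immediately before a half-space $H$ splits the piece of $H$ in two and leaves the other pieces unchanged. Do this once for each of our $m$ half-spaces $H$, so that the piece of $H$ has volume exactly $v$ and lies within distance $\epsilon$ of the boundary of $H$. This is possible, because the original piece of $H$ had volume at least $v$ and was contained in the plank. Call the resulting $m$ pieces \emph{special}. With at most $\kappa/W=m$ further insertions, we can split all other pieces into parts of volume at most $W$. Finally, discard the half-spaces with empty pieces, and translate each remaining half-space inward until its boundary supports its piece. This does not change the pieces.

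We obtain a peeling $H_1,\ldots,H_n$ with $n\le 4m$. From now on, $K_i$ and $A_i$ refer to this peeling, and $u_i$ is a unit normal vector of $H_i$.
\smallskip

\textbf{Step 2: The questions.} We maintain a convex set $L$, starting with $L=B^d$. A \emph{question} is a pair $(\phi,\ell)$, where $\phi\in\mathcal N$ and $\ell$ is an integer. It is \emph{available} if it has not been asked before, $\phi$ fits the current set $L$, and $\ell=\lfloor\Vol(L\cap H(\phi))/V\rfloor$. By Proposition~\ref{prop2}, only finitely many questions are available at any time. As long as there is one, we ask the one whose frame comes first in $\mathcal N$.

The answer is \emph{yes} if there is an index $i$ such that
\begin{equation}\label{eqyes}
\emptyset\ne L\cap H_i\subset H(\phi),
\end{equation}
and at least one of the following two conditions holds:
\begin{itemize}
\item[(a)] $\ell\le 2$;
\item[(b)] $\ell V\le\Vol A_i+V$ and $\wid_{u_i}Q_1(\phi)\le2\wid_{u_i}A_i$.
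\end{itemize}
In this case, we \emph{charge} the answer to one such index $i$ and replace $L$ by $L\setminus H(\phi)$. Otherwise, the answer is \emph{no} and $L$ stays the same.

By \eqref{eqyes}, no index is charged twice, so at most $4m$ answers are positive. By Proposition~\ref{prop2} and the bound $\ell=O(\rho)$, the number of questions asked is at most some $q=\rho^{O(1)}m$, independent of the covering. The sequence of answers determines all the questions, all the sets $L$, and the moment when we stop. Hence, as the covering varies, the number of different sequences of questions and answers is at most $\sum_{j\le4m}\binom qj=\rho^{O(m)}$.

To each such sequence we assign a container: the set of all $u\in S^{d-1}$ such that $\wid_uQ_1(\phi)\le2\epsilon$ for some frame $\phi$ that received a positive answer. If $T$ is the linear part of $\phi$, then $\wid_uQ_1(\phi)=2\|(T^{-1})^{\top}u\|_1$. Since $\Vol Q_2(\phi)\ge V$, we have $|\det T|=O(1/V)$, and the convex set $\{y:\|(T^{-1})^{\top}y\|_1\le\epsilon\}$ has volume $O(\epsilon^d/V)$. This set contains the segment from the origin to each of its unit vectors, so these vectors form a set of measure $O(\epsilon^d/V)$. Thus, the container has measure $O(m\epsilon^d/V)=O(\rho m^2\epsilon^d)$, which proves part 1.
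\smallskip

\textbf{Step 3: When we stop, $\Vol L\le V$.} Suppose not, and let $i$ be the first index with $L\cap H_i\ne\emptyset$. Then $L\subset K_{i-1}$. Define a convex set $K\supset L$ and a half-space $H\supset H_i$ as follows.
\begin{itemize}
\item[] \emph{Case A.} If $\Vol(L\cap H_i)<V$, let $K=L$, and let $H$ be the translate of $H_i$ with $\Vol(L\cap H)=V$.
\item[] \emph{Case B.} Otherwise, let $K=K_{i-1}$ and $H=H_i$.
\end{itemize}
Put $A=K\cap H$. In both cases, $V\le\Vol(L\cap H)\le\Vol A\le W$, and the boundary of $H$ supports $A$. By Proposition~\ref{prop1}, there is a frame $\psi$ such that $A\subset Q_1(\psi)$, $H=\{\psi_1\ge-1\}$, and $\psi_1(p)=1$ for some point $p$ of the closure $\overline A$. By the convexity of $K$, for every $s\ge0$ we have
\begin{equation}\label{eqhom}
K\cap\{\psi_1\ge-1-2s\}\subset p+(1+s)(\overline A-p)\subset Q_{1+2s}(\psi).
\end{equation}

Let $\phi\in\mathcal N$ be close to $\psi$. Then $A\subset H(\phi)$. We claim that $\psi_1\ge-1-2\eta$ on $K\cap H(\phi)$. If not, this convex set would contain a point with $-2\le\psi_1<-1-2\eta$. By \eqref{eqhom}, such a point lies in $Q_2(\psi)$, so it satisfies $\phi_1<-1-\eta$, contrary to the definition of $H(\phi)$. Applying \eqref{eqhom} with $s=\eta$, we now get
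$$K\cap H(\phi)\subset Q_{1+2\eta}(\psi)\subset Q_2(\phi),\qquad\Vol(K\cap H(\phi))\le(1+\eta)^d\Vol A\le\Vol A+V.$$
It follows that $\phi$ fits $L$, and that $\ell=\lfloor\Vol(L\cap H(\phi))/V\rfloor$ satisfies $\ell V\le\Vol A+V$. In Case A, this gives (a). In Case B, we have $A=A_i$, and (b) follows from $Q_1(\phi)\subset Q_2(\psi)$.

Since we have stopped, the question $(\phi,\ell)$ was asked earlier, when the current set was some $L'\supset L$ that $\phi$ fits. The convex set $L'\cap H$ meets $Q_2(\phi)$, as it contains $L\cap H$. By closeness, each of its points in $Q_3(\phi)$ lies in $L'\cap H(\phi)$, and hence in $Q_2(\phi)$. Being connected, $L'\cap H$ is therefore contained in $Q_2(\phi)$, and so in $H(\phi)$. Thus, \eqref{eqyes} held for $L'$, and the answer was positive. But then $L\cap H(\phi)=\emptyset$, a contradiction.
\smallskip

\textbf{Step 4: Comparing volumes.} Let $I$ be the set of indices $i$ that were charged for a question satisfying (b). A positive answer reduces the volume of $L$ by at most $(\ell+1)V$. This is at most $\Vol A_i+2V$ if the answer is charged to some $i\in I$, and at most $3V$ otherwise. By Step 3,
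$$\sum_{i=1}^n\Vol A_i=\kappa\le V+12mV+\sum_{i\in I}\Vol A_i.$$
So the pieces $A_i$ with $i\notin I$ have total volume at most $13mV=mv/2$, and at least $m/2$ special pieces have their indices in $I$. For each of them $\wid_{u_i}A_i\le\epsilon$, and (b) shows that $u_i$ belongs to the container.
\end{proof}

\section{Proof of Theorem~\ref{thm1} -- Upper bound}\label{sec3}

We prove Theorem~\ref{thm2} by a greedy algorithm. In its analysis, we move points along supporting normals in order to separate them, a device used by Dudley~\cite{Dud74} and by Bronshtein and Ivanov~\cite{BrI75} for approximating convex bodies. The algorithm is also related to the peeling of coresets in~\cite{AHY08}.

We may assume that all widths are less than $2$. Group the planks according to a coordinate in which their normal vector is largest in absolute value. Keeping one group, we lose a factor of at most $d$ in $\sum w_i^{d/2}$. So we may assume that every plank has a normal vector of the form $p=(a,1)$ with $a\in[-1,1]^{d-1}$. Let $K_0$ be the unit ball centered at $(2,0,\ldots,0)$. Then every point $(b,z)\in K_0\subset\R^{d-1}\times\R$ satisfies $1\le\|b\|\le3$.

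Suppose that $K_{i-1}$ is nonempty. Among the unused planks, choose one for which $\sup_{x\in K_{i-1}}\langle p,x\rangle$ is \emph{largest}. Denote its normal vector by $p_i=(a_i,1)$, its width by $w_i$, and the supremum by $\lambda_i$. The supremum is attained at a point $x_i=(b_i,z_i)$ of the closure of $K_{i-1}$. Put
$$P_i'=\{x:\lambda_i-w_i\|p_i\|\le\langle p_i,x\rangle\le\lambda_i\},\qquad K_i=K_{i-1}\setminus P_i'.$$
All the sets $K_i$ are convex. If one of them is empty, we are done. We assume that we run out of planks first, and show that then $\sum w_i^{d/2}=O(1)$.

Let $j<i$. The $i$-th plank was a candidate at step $j$, so $\lambda_i\le\lambda_j$ and $\langle p_i,x_j\rangle\le\lambda_j=\langle p_j,x_j\rangle$. On the other hand, $x_i$ lies in the closure of $K_j$, so $\langle p_j,x_i\rangle\le\lambda_j-w_j$. Since $p_i$ and $p_j$ have the same last coordinate, we obtain
\begin{equation}\label{eqsep}
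\langle a_j-a_i,b_j\rangle\ge0,\qquad\langle a_i-a_j,b_i\rangle\ge w_j-(\lambda_j-\lambda_i).
\end{equation}

Let $T_i\subset\R^{d-1}$ be the set of points within distance $\frac12\sqrt{w_i}$ of the segment $\{a_i+sb_i:1\le s\le2\}$, and let $I_i=[\lambda_i-w_i/2,\ \lambda_i-w_i/4]$.

\begin{prop}\label{prop3}
The sets $T_i\times I_i\subset\R^d$ are pairwise disjoint.
\end{prop}

\begin{proof}
Suppose that $j<i$ and that $I_i$ meets $I_j$. Then $(\lambda_j-\lambda_i)+w_i/4\le w_j/2$, whence $w_i\le2w_j$ and $\lambda_j-\lambda_i\le w_j/2$. Using \eqref{eqsep} and the inequality $\|x+y\|^2\ge4\langle x,y\rangle$, for all $s,t\in[1,2]$ we get
$$\|(a_j+sb_j)-(a_i+tb_i)\|^2\ge4s\langle a_j-a_i,b_j\rangle+4t\langle a_i-a_j,b_i\rangle\ge2w_j.$$
As $\frac12\sqrt{w_i}+\frac12\sqrt{w_j}<\sqrt{2w_j}$, the sets $T_i$ and $T_j$ are disjoint.
\end{proof}

The segment defining $T_i$ has length at least $1$. Therefore,
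$$\Vol(T_i\times I_i)=\Omega\big(w_i^{(d-2)/2}\cdot w_i\big)=\Omega\big(w_i^{d/2}\big).$$
All these sets lie within distance $O(1)$ of the origin, so $\sum w_i^{d/2}=O(1)$. This proves Theorem~\ref{thm2}, and with it Theorem~\ref{thm1}. \qed

\section{Proof of Theorem~\ref{thm3}}\label{sec4}

It suffices to treat $d=3$, because for $d>3$ we can replace every plank $P$ by $P\times\R^{d-3}$. We may also assume that $\epsilon$ is smaller than a suitable absolute constant.

Our planks will fail to cover the cube $X=[-\frac12,\frac12]^3\subset B^3$. Put
$$P(u,t)=\{x\in X:|\langle u,x\rangle-t|\le\epsilon\},\qquad\Lambda=\epsilon\mathbb Z\cap[-2,2].$$
The intersection of $X$ with a plank of width $\epsilon$ and unit normal vector $u$ is contained in $P(u,t)$ for some $t\in\Lambda$. So we need unit vectors $u_1,\ldots,u_k$ such that the sets $P(u_i,t_i)$ do not cover $X$ for any $t_1,\ldots,t_k\in\Lambda$. Plane sections of $X$ have area at most $3\pi/4$, so $\Vol P(u,t)\le5\epsilon$.

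Divide $X$ into equal cubical \emph{cells} of side $r=1/\lceil\epsilon^{-0.3}\rceil$. For a function $h$ on $X$, let $\bar h$ be the function whose value on each cell is the average of $h$ over that cell. A \emph{weight} is a function $\omega:X\to[0,1]$ that is constant on each cell. Given $u_i$ and $t_i$, let $\chi_i$ be the indicator function of $P(u_i,t_i)$. Note that $\bar\chi_i=O(\epsilon/r)=O(\epsilon^{0.7})$. For $J\subset[k]=\{1,\ldots,k\}$, write $F_J=\sum_{j\in J}\chi_j$.

The plan is to replace the functions $\chi_i$ by their averages one at a time, as in Lindeberg's replacement method. The next lemma provides an order in which this can be done with a small error.

\begin{lem}\label{lem2}
There is an absolute constant $\beta>0$ such that for all small $\epsilon$ and all $k\le\epsilon^{-1}\log(1/\epsilon)$, one can find $u_1,\ldots,u_k\in S^2$ with the following property. For any $t_1,\ldots,t_k\in\Lambda$, any weight $\omega$, and any $J\subset[k]$ with $|J|>1/(20\epsilon)$, there is $i\in J$ such that
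\begin{equation}\label{eqkey}
\int_{\{F_{J\setminus\{i\}}=0\}}\omega\,(\chi_i-\bar\chi_i)\le\epsilon^{1+\beta}.
\end{equation}
\end{lem}

To deduce the theorem, take these vectors and arbitrary $t_1,\ldots,t_k\in\Lambda$. Set
$$\omega_J=\prod_{j\in[k]\setminus J}(1-\bar\chi_j),\qquad\Phi(J)=\int_X\omega_J\prod_{j\in J}(1-\chi_j).$$
Then $\Phi([k])$ is the volume of the uncovered part of $X$. For $i\in J$, the difference $\Phi(J\setminus\{i\})-\Phi(J)$ equals the left-hand side of \eqref{eqkey} with $\omega=\omega_J$. Starting from $[k]$ and repeatedly deleting the index supplied by the lemma, we reach a set $J_0$ with
$$|J_0|\le1/(20\epsilon)\qquad\text{and}\qquad\Phi(J_0)\le\Phi([k])+k\epsilon^{1+\beta}.$$
The set $\{F_{J_0}=0\}$ has volume at least $3/4$. By Markov's inequality, so does the set where $\sum_{j=1}^k\bar\chi_j\le20k\epsilon$. On the latter set $\omega_{J_0}\ge e^{-40k\epsilon}$, because $\bar\chi_j\le1/2$ for all $j$. Consequently,
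$$\Phi([k])\ge\tfrac12e^{-40k\epsilon}-k\epsilon^{1+\beta}.$$
For $k\le\frac\beta{80}\epsilon^{-1}\log(1/\epsilon)$, the right-hand side is at least $\frac12\epsilon^{\beta/2}-\epsilon^\beta\log(1/\epsilon)>0$, and Theorem~\ref{thm3} follows.
\medskip

The proof of Lemma~\ref{lem2} rests on the fact that in $\R^3$ the integral of a bounded function over a plane varies continuously as the plane is translated, for almost all directions. This fact and its Fourier-analytic proof are due to Falconer~\cite{Fal80}. We use the following quantitative form.

\begin{prop}\label{prop4}
For a measurable function $h:X\to[0,1]$, let
$$\Delta_h(u)=\max_{t\in\Lambda}\Big|\int_{P(u,t)}(h-\bar h)\Big|.$$
If $u$ is uniformly distributed on $S^2$, then $\E\,\Delta_h(u)=O(\epsilon^{1.1})$.
\end{prop}

\begin{proof}
Extend $h_0=h-\bar h$ by zero outside $X$, and let $\mathcal R_u(t)$ be the integral of $h_0$ over the plane $\langle u,x\rangle=t$. The Fourier transform of $\mathcal R_u$ is $s\mapsto\widehat{h_0}(su)$. Put
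$$N(u)^2=\int_{\R}s^2|\widehat{h_0}(su)|^2\,ds.$$
Integrating in polar coordinates and using Plancherel's theorem, we get $\E N(u)^2=O(\|h_0\|_2^2)=O(1)$. If $N(u)$ is finite, then, after a change on a null set, $\mathcal R_u$ is absolutely continuous and its derivative has $L^2$-norm $O(N(u))$. By the Cauchy--Schwarz inequality,
$$|\mathcal R_u(t)-\mathcal R_u(t')|=O\big(N(u)|t-t'|^{1/2}\big).$$
The integral of $\mathcal R_u$ over any interval is the integral of $h_0$ over a plank. Only the cells that meet one of the two boundary planes contribute to it, so it is $O(r)$. Comparing $\mathcal R_u(t)$ with its average over $[t,t+r^{2/3}]$, we find that $|\mathcal R_u(t)|=O((1+N(u))r^{1/3})$ for every $t$. Hence, $\Delta_h(u)=O((1+N(u))\epsilon^{1.1})$.
\end{proof}

We cannot apply this directly to \eqref{eqkey}, because the numbers $t_j$ are chosen after all directions are known, and there are too many choices for a union bound. Instead, we show that a failure of \eqref{eqkey} can be detected from a small random subset of the planks. Subsampling is used in a similar way by Katz and Trevisan~\cite{KaT00} for locally decodable codes. The complex-analytic step below is borrowed from work on population recovery \cite{MoS13,DOS17}.

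\begin{proof}[Proof of Lemma~\ref{lem2}]
Set $p=10^{-3}$ and $\beta=p/200$. Call a weight \emph{rounded} if its values are integer multiples of $\epsilon$. Rounding a weight down changes the integral in \eqref{eqkey} by at most $10\epsilon^2$. Hence, it is enough to prove \eqref{eqkey} for rounded weights, with $\frac12\epsilon^{1+\beta}$ on the right-hand side.
\smallskip

\textbf{Step 1: Choosing the directions.} Let $u_1,\ldots,u_k$ be independent and uniformly distributed, and let $\theta_{ij}$ be the angle between $u_i$ and $u_j$. A \emph{sample} consists of a set $R\subset[k]$, numbers $t_j\in\Lambda$ for $j\in R$, and a rounded weight $\omega$. Together with the vectors $u_j$, $j\in R$, it determines the functions $h_s=\omega\cdot\mathbf 1_{\{F_R=s\}}$ for $s=0,1,\ldots$ We call $u\in S^2$ \emph{exceptional} for the sample if
$$\sum_{s\ge0}2^{-s}\Delta_{h_s}(u)\ge\epsilon^{1.05}.$$
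By Proposition~\ref{prop4} and Markov's inequality, the exceptional vectors form a set of measure $O(\epsilon^{0.05})$. We claim that the following two statements hold with probability tending to $1$ as $\epsilon\to0$.
\begin{itemize}
\item[(A)] For every integer $n$ with $1/(20\epsilon)<n\le k$ and every sample with $|R|\le2pn$, fewer than $n/2$ of the vectors $u_i$, $i\notin R$, are exceptional.
\item[(B)] $\sum_{i\ne j}\min\{1,\epsilon/\sin\theta_{ij}\}^2\le\epsilon^{-0.6}$.
\end{itemize}

To prove (A), fix $n$. There are $O(\epsilon^{-0.9})=o(n)$ cells, so the number of rounded weights is at most $\epsilon^{-pn}$. The number of samples with $|R|\le2pn$ is therefore at most $(1+k|\Lambda|)^{2pn}\epsilon^{-pn}\le\epsilon^{-7pn}$. Fix one of them, and condition on the vectors $u_j$, $j\in R$. The other vectors remain independent and uniform. Since $k/n=O(\log(1/\epsilon))$, the probability that at least $n/2$ of them are exceptional is at most
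$$\binom{k}{\lceil n/2\rceil}\big(O(\epsilon^{0.05})\big)^{\lceil n/2\rceil}\le\epsilon^{0.02n}.$$
Thus, (A) fails with probability at most $\sum_{n>1/(20\epsilon)}\epsilon^{0.013n}=o(1)$.

For (B), note that $\min\{1,y\}^2\le y^{3/2}$ and $\E(\sin\theta_{ij})^{-3/2}=\frac12\int_0^\pi(\sin\theta)^{-1/2}d\theta<\infty$. The sum has expectation $O(k^2\epsilon^{1.5})=o(\epsilon^{-0.6})$, and Markov's inequality applies.

From now on, fix vectors satisfying (A) and (B). Suppose, for a contradiction, that for some $t_1,\ldots,t_k\in\Lambda$, some rounded weight $\omega$, and some set $J$ of size $n>1/(20\epsilon)$, the integral in \eqref{eqkey} exceeds $\frac12\epsilon^{1+\beta}$ for every $i\in J$.
\smallskip

\textbf{Step 2: A generating function.} For $i\in J$, consider the polynomial
$$G_i(\zeta)=\int_X\omega\,(\chi_i-\bar\chi_i)\,\zeta^{F_{J\setminus\{i\}}}.$$
Its constant term is the integral in \eqref{eqkey}, and $|G_i|\le10\epsilon$ on the complex unit disk. The function $\log(|G_i|/(10\epsilon))$ is subharmonic and nonpositive there. Its average over the circle $|\zeta|=1-p$ is at least its value at $0$, which exceeds $\log(\epsilon^\beta/20)$. The arc $|\arg\zeta|\le p/2$ makes up a fraction $p/(2\pi)$ of this circle, so it contains a point $\zeta_i$ with
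\begin{equation}\label{eqarc}
|G_i(\zeta_i)|\ge10\epsilon\,(\epsilon^\beta/20)^{2\pi/p}\ge2\epsilon^{1.05}.
\end{equation}
Here we used that $2\pi\beta/p<0.05$. We can write $\zeta_i=1-p+pz_i$ with $|z_i|\le1/2$.
\smallskip

\textbf{Step 3: Passing to a random subset.} Form $R\subset J$ by including each element independently with probability $p$. For $i\in J$, let
$$Y_i=\int_X\omega\,(\chi_i-\bar\chi_i)\,z_i^{F_{R\setminus\{i\}}},$$
with the convention $0^0=1$. For every $x\in X$, the variable $F_{R\setminus\{i\}}(x)$ is binomial with parameters $F_{J\setminus\{i\}}(x)$ and $p$. Hence, $\E Y_i=G_i(\zeta_i)$.

The value of $Y_i$ does not depend on whether $i\in R$. Adding or removing an element $j\ne i$ changes it by at most
$$c_{ij}=2\int_X\chi_j(\chi_i+\bar\chi_i)=O\big(\epsilon\min\{1,\epsilon/\sin\theta_{ij}\}+\epsilon^{1.7}\big).$$
By the Efron--Stein inequality \cite[Chapter 3]{BLM13}, a real function of independent variables that changes by at most $c_j$ when the $j$-th variable is altered has variance at most $\frac14\sum c_j^2$. Applying this to the real and imaginary parts of $Y_i$ and using (B), we obtain
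$$\sum_{i\in J}\E|Y_i-\E Y_i|^2\le\sum_{i\ne j}c_{ij}^2=O\big(\epsilon^{1.4}+k^2\epsilon^{3.4}\big)=O(\epsilon^{1.3}).$$
By \eqref{eqarc} and Chebyshev's inequality, the expected number of indices $i\in J$ with $|Y_i|<\epsilon^{1.05}$ is $O(\epsilon^{1.3-2.1})=o(n)$. Moreover, $|R|\le2pn$ with probability at least $1/2$. So we can fix a set $R$ with $|R|\le2pn$ such that $|Y_i|\ge\epsilon^{1.05}$ for at least $n/2$ indices $i\in J\setminus R$.

Consider the sample formed by $R$, the numbers $t_j$ for $j\in R$, and $\omega$. We have $\int h_s\bar\chi_i=\int\bar h_s\chi_i$, so each of these indices $i$ satisfies
$$\epsilon^{1.05}\le|Y_i|=\Big|\sum_{s\ge0}z_i^s\int_X\chi_i\,(h_s-\bar h_s)\Big|\le\sum_{s\ge0}2^{-s}\Delta_{h_s}(u_i).$$
Thus, at least $n/2$ vectors $u_i$ with $i\notin R$ are exceptional for this sample, contradicting (A).
\end{proof}

\section{Concluding remarks}\label{sec5}

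\textbf{1.} Makai and Pach~\cite{MaP83} also conjectured that every sequence of planks with divergent total width permits a translative covering of $\R^d$. Ruzsa showed that this would imply Conjecture~\ref{conj1} (see \cite[Section 6]{KuP17}), so it also fails for all $d\ge3$.

A counterexample can be built directly as follows. Given $\varrho>0$, a scaled version of Theorem~\ref{thm3} provides finitely many planks of a common width $3w\le\varrho$, with total width at least $3$, that permit no translative covering of a ball of radius $\varrho/2$. Narrow them to width $w$. However the narrowed planks are translated, every closed ball of radius $\varrho$ contains a closed ball of radius $w$ that misses them all. Start with $\varrho=1$, repeat the construction with $w$ in place of $\varrho$, and so on. Altogether, the planks have infinite total width. For any translates of them, we obtain a nested sequence of closed balls in $B^d$ whose common point is uncovered.
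\smallskip

\textbf{2.} Theorem~\ref{thm3} is false in the plane, by the case $d=2$ of Theorem~\ref{thm2}. The proof of Proposition~\ref{prop4} shows where the third dimension is needed: polar coordinates in $\R^3$ supply the factor $s^2$, which amounts to a full derivative of $\mathcal R_u$. In the plane they supply only $|s|$.
\smallskip

\textbf{3.} The covering in Section~\ref{sec3} is explicit. For $k$ planks, it takes at most $k^2$ maximizations of a linear function over the intersection of a ball with at most $k$ half-spaces. In contrast, both lower bounds rely on random directions. It would be interesting to find explicit sets of directions that attain them, and to determine how the constants in Theorem~\ref{thm1} depend on $d$.

\begin{thebibliography}{99}

\bibitem{AHY08} P. K. Agarwal, S. Har-Peled, and H. Yu, Robust shape fitting via peeling and grating coresets, \emph{Discrete Comput. Geom.} 39 (2008), 38--58.

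\bibitem{Ban51} T. Bang, A solution of the ``plank problem'', \emph{Proc. Amer. Math. Soc.} 2 (1951), 990--993.

\bibitem{BaL88} I. B\'ar\'any and D. G. Larman, Convex bodies, economic cap coverings, random polytopes, \emph{Mathematika} 35 (1988), 274--291.

\bibitem{BLM13} S. Boucheron, G. Lugosi, and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{BrMP05} P. Brass, W. Moser, and J. Pach, \emph{Research Problems in Discrete Geometry}, Springer, 2005.

\bibitem{BrI75} E. M. Bronshtein and L. D. Ivanov, The approximation of convex sets by polyhedra, \emph{Siberian Math. J.} 16 (1975), 852--853.

\bibitem{DOS17} A. De, R. O'Donnell, and R. Servedio, Sharp bounds for population recovery, arXiv:1703.01474.

\bibitem{Dud74} R. M. Dudley, Metric entropy of some classes of sets with differentiable boundaries, \emph{J. Approx. Theory} 10 (1974), 227--236.

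\bibitem{Fal80} K. J. Falconer, Continuity properties of $k$-plane integrals and Besicovitch sets, \emph{Math. Proc. Cambridge Philos. Soc.} 87 (1980), 221--226.

\bibitem{Gr81} H. Groemer, On coverings of convex sets by translates of slabs, \emph{Proc. Amer. Math. Soc.} 82 (1981), 261--266.

\bibitem{KaT00} J. Katz and L. Trevisan, On the efficiency of local decoding procedures for error-correcting codes, in: \emph{Proc. 32nd ACM Symposium on Theory of Computing}, 2000, 80--86.

\bibitem{KlW82} D. J. Kleitman and K. J. Winston, On the number of graphs without 4-cycles, \emph{Discrete Math.} 41 (1982), 167--172.

\bibitem{KuP17} A. Kupavskii and J. Pach, From Tarski's plank problem to simultaneous approximation, \emph{Amer. Math. Monthly} 124 (2017), 494--505; arXiv:1511.08111.

\bibitem{KuP26} A. Kupavskii and J. Pach, Non-dissective coverings by planks, in: \emph{42nd International Symposium on Computational Geometry (SoCG 2026)}, LIPIcs 367, Article 67; arXiv:2511.20047.

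\bibitem{Mac51} A. M. Macbeath, A compactness theorem for affine equivalence-classes of convex regions, \emph{Canad. J. Math.} 3 (1951), 54--61.

\bibitem{MaP83} E. Makai, Jr. and J. Pach, Controlling function classes and covering Euclidean space, \emph{Studia Sci. Math. Hungar.} 18 (1983), 435--459.

\bibitem{MoS13} A. Moitra and M. Saks, A polynomial time algorithm for lossy population recovery, in: \emph{Proc. 54th IEEE Symposium on Foundations of Computer Science}, 2013, 110--116.

\end{thebibliography}

\end{document}
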